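\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\G}{\mathbb{G}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\der}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{spt}

\newtheorem{The}{Theorem}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Pro}[The]{Proposition}
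\newtheorem{Cor}[The]{Corollary}

\begin{document}
\title[Isoperimetric inequality in codimension two]
{The isoperimetric inequality in codimension two in stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the stratified groups where closed submanifolds of codimension two satisfy the isoperimetric inequality for the spherical Hausdorff measures of the Carnot-Carath\'eodory distance. They are exactly the groups where all bounded solutions of a first order div-curl system are constant. The result has no restriction on the step and its proof uses no horizontal surfaces. The inequality holds in all complex stratified groups and in all groups of Heisenberg type except two, while it fails in the Engel group.
\end{abstract}

\maketitle

\section{Introduction}

A basic test for a notion of surface measure is the isoperimetric inequality: a closed submanifold of small measure should bound a chain of small measure. For the Hausdorff measures of a Carnot-Carath\'eodory distance, this is the filling problem raised by Gromov in 0.7 of \cite{Gr}. For closed hypersurfaces the answer is positive in every stratified group, by the work of Pansu and Varopoulos, \cite{Pan}, \cite{VSC}.

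In higher codimension the measure itself had to be understood first. Magnani and Vittone \cite{MV} attached a degree and an intrinsic measure to every submanifold. Le Donne and Magnani \cite{LM} proved that in the Engel group this measure is equivalent to the spherical Hausdorff measure for all $C^{1,1}$ submanifolds. For submanifolds of maximal degree, which are the generic ones, the equivalence holds in all stratified groups, \cite{Mag}, \cite{MTV}, and the authors of \cite{MTV} indicate isoperimetric inequalities as a natural next step.

Such inequalities are known in special groups. Young \cite{You} computed the higher filling functions of the Heisenberg groups, and Gruber \cite{Gru} extended the method to groups that have a suitable lattice and a regular isotropic subspace in the first layer. Already in codimension two, this method needs a triangulation with horizontal two dimensional faces. Many groups contain no horizontal surface at all, and to our knowledge no general criterion was available in any codimension greater than one.

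Here we give a necessary and sufficient condition in codimension two, valid in all stratified groups. Let $\G$ have topological dimension $n\geq3$ and Hausdorff dimension $Q$. Chains and cycles are integral currents with compact support. If a chain $T$ has codimension $c=1,2$, we write $\M(T)$ for its mass in a left invariant Riemannian metric and $\A(T)$ for its intrinsic measure of degree $Q-c$. The latter is equivalent to its spherical Hausdorff measure $\cS^{Q-c}$, counted with multiplicity. For a cycle $T$ of codimension two we set
\[
\Fill(T)=\inf\{\A(D)\mid \der D=T\}.
\]
Let $X_1,\ldots,X_m$ be an orthonormal basis of the first layer $V_1$ and let $K$ be the kernel of the bracket $\Lambda^2V_1\to V_2$. For a horizontal field $\xi=\sum_i\xi_iX_i$ and for $\kappa=\sum_{i<j}\kappa_{ij}X_i\wedge X_j\in K$, we define
\begin{equation}\label{divcurl}
\dv\xi=\sum_{i}X_i\xi_i,\qquad
(\curl\xi)(\kappa)=\sum_{i<j}\kappa_{ij}\,(X_i\xi_j-X_j\xi_i).
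\end{equation}
Our main result is the following.

\begin{The}\label{main}
For a stratified group $\G$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] There is $C>0$ such that every smooth, closed, oriented, embedded submanifold $\Sigma$ of codimension two satisfies
\begin{equation}\label{isop}
\Fill(\Sigma)\leq C\,\cS^{Q-2}(\Sigma)^{\frac{Q-1}{Q-2}}.
\end{equation}
\item[(ii)] There is $C>0$ such that $\Fill(T)\leq C\,\A(T)^{\frac{Q-1}{Q-2}}$ for every cycle $T$ of codimension two.
\item[(iii)] There is $C>0$ such that every cycle $T$ of codimension two bounds a chain $D$ with
\begin{equation}\label{coarse}
\M(D)\leq C\Big(\M(T)+\M(T)^{\frac{Q-1}{Q-2}}\Big).
\end{equation}
\item[(iv)] Every bounded smooth solution of $\dv\xi=0$, $\curl\xi=0$ on $\G$ has constant coefficients $\xi_i$.
\end{enumerate}
\end{The}

We call (iv) the {\em Liouville property}. The exponent in \eqref{isop} is forced by dilations. Condition (iii) says that the Riemannian filling function in codimension two has the least growth that dilations allow, see Remark~\ref{sharp}.

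In most cases the Liouville property can be read from the first two layers. Let $K^\perp\subset\Lambda^2V_1^*$ be the space of 2-forms that vanish on $K$, that is, of the forms $f([X,Y])$ with $f\in V_2^*$.

\begin{The}\label{algebra}
Let $\G$ be a stratified group of any step.
\begin{enumerate}
\item[(a)] If $K^\perp\otimes\C$ contains no nonzero decomposable form, then \eqref{isop} holds.
\item[(b)] If $K^\perp$ contains a nonzero decomposable form, then \eqref{isop} fails.
\item[(c)] If $\G$ is a complex stratified group, regarded as a real one, then \eqref{isop} holds.
\item[(d)] If $\G$ is the quaternionic Heisenberg group of dimension seven, then \eqref{isop} fails.
\end{enumerate}
\end{The}

The assumption of (a) holds for a generic bracket $\Lambda^2V_1\to V_2$ whenever $\dim V_2\leq\binom{m-2}{2}$, by Theorem~1.1 of \cite{PS}. For comparison, the assumptions of \cite{Gru} force $n-m<m$, and a generic bracket with $\dim V_2\geq2m-3$ admits no horizontal surfaces. Case (b) consists of the groups that have the first Heisenberg group $\He^1$ as a quotient, and it contains the Engel group. In view of (d), such quotients are not the only obstruction.

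\begin{Cor}\label{htype}
Inequality \eqref{isop} holds in every group of Heisenberg type, with exactly two exceptions: $\He^1$ and the quaternionic Heisenberg group of dimension seven.
\end{Cor}

For instance, the octonionic Heisenberg group of dimension $15$ has no horizontal surfaces, and its filling function for $13$-cycles grows like $t^{21/20}$.

Theorem~\ref{main} also gives a Sobolev inequality on minimizing hypersurfaces with a constant that depends only on the group. For general hypersurfaces, Sobolev inequalities with additional geometric terms are studied in \cite{Mon}. Below, $\nu_H$ is the horizontal part of the unit normal, $\nabla_H$ is the horizontal gradient and $\mu_{n-1}$ is the Riemannian surface measure.

\begin{Cor}\label{sobolev}
Let $\G$ have the Liouville property. Let $S$ be a smooth oriented hypersurface such that $\A(\Omega)=\Fill(\der\Omega)$ for every compact smooth domain $\Omega\subset S$. Then every $u\in C_c^\infty(S)$ satisfies
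\[
\Big(\int_S|u|^{\frac{Q-1}{Q-2}}\,|\nu_H|\,d\mu_{n-1}\Big)^{\frac{Q-2}{Q-1}}
\leq C(\G)\int_S|\nabla_Hu\wedge\nu_H|\,d\mu_{n-1}.
\]
\end{Cor}

The proof of Theorem~\ref{main} has two parts. In Section~\ref{sectfill} we solve the div-curl system to obtain a real filling, spread over the whole group. Since the cycle is integral, this filling is the differential of a circle valued map. The isoperimetric inequality for hypersurfaces then provides a level set of this map with the right mass. The link between cycles of codimension two, circle valued maps and the coarea formula is classical, see \cite{Fed}, \cite{ABL}, \cite{ABO}. Our operator $\curl$ is the first order part of Rumin's differential \cite{Rum} on 1-forms. Linear $L^1$ estimates for Rumin's differential in Heisenberg groups are proved in \cite{BFP}.

In Section~\ref{sectlarge} we start from a nonconstant bounded solution and use Kirillov's theory to find one that is concentrated near a subgroup. We cut it off and replace its differential with the zero set of a random function. The resulting submanifolds violate \eqref{isop} if the subgroup has volume growth of degree less than $Q-4$. An algebraic argument gives this bound whenever $\He^1$ is not a quotient of $\G$, and the remaining groups are treated directly.

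The passage from real to integer fillings is special to codimension two, and we make no claim in higher codimension.

\section{Notation and known results}\label{sectbasic}

A stratified group $\G$ is a connected, simply connected Lie group whose Lie algebra splits as $\g=V_1\oplus\cdots\oplus V_s$, where $[V_1,V_i]=V_{i+1}$ and $V_{s+1}=0$. We have $n=\dim\g\geq3$, $m=\dim V_1\geq2$ and $Q=\sum_i i\dim V_i\geq3$. The dilation $\delta_\lambda$ multiplies $V_i$ by $\lambda^i$. We fix a basis $X_1,\ldots,X_n$, ordered according to the layers, and the left invariant Riemannian metric that makes it orthonormal. Norms, balls, neighbourhoods, the volume $|E|$ and the $k$-dimensional measures $\mu_k$ refer to this metric. The Carnot-Carath\'eodory distance of $x$ from the identity is $\|x\|$. Coefficients of fields and forms are always taken in the left invariant frame. The horizontal part of a 1-form $\alpha$ is the field $\alpha_H=\sum_{i\leq m}\alpha(X_i)X_i$.

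The isoperimetric inequality for hypersurfaces will be used in the form
\begin{equation}\label{sob}
\|u\|_{L^{Q/(Q-1)}}\leq C\int_\G|du|
\end{equation}
for compactly supported $u\in W^{1,1}$, see \cite{VSC}.

A multivector has degree $j$ if $\delta_\lambda$ multiplies it by $\lambda^j$. For $c=1,2$, the largest degree of an $(n-c)$-vector is $Q-c$. If $T$ is a chain of codimension $c$, with unit tangent multivector $\tau$ and mass measure $\|T\|$, we set
\[
\A(T)=\int|\tau^{Q-c}|\,d\|T\|,
\]
where $\tau^{Q-c}$ is the component of degree $Q-c$. If $\nu^1,\ldots,\nu^c$ are orthonormal conormals, then $|\tau^{Q-c}|=|\nu^1_H\wedge\cdots\wedge\nu^c_H|$. From the definition we get
\begin{equation}\label{scaling}
\A(T)=\lambda^{c-Q}\A(\delta_\lambda T)\leq\lambda^{c-Q}\M(\delta_\lambda T),
\qquad \A(T)=\lim_{\lambda\to\infty}\lambda^{c-Q}\M(\delta_\lambda T).
\end{equation}
The next fact is contained in \cite{Mag} and \cite{MTV}.

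\begin{Lem}\label{area}
There is $C>0$, depending only on the group and its distance, such that on every $C^1$ submanifold of codimension $c=1,2$ we have
\[
C^{-1}\cS^{Q-c}\leq|\tau^{Q-c}|\,\mu_{n-c}\leq C\,\cS^{Q-c}.
\]
\end{Lem}

Lower bounds for fillings come from calibrations. The {\em flux} of a smooth horizontal field $\eta$ through a chain $D$ of codimension one is $D(\iota_\eta\mathrm{vol})$.

\begin{Lem}\label{flux}
If $\dv\eta=0$ and $|\eta|\leq1$, then the flux of $\eta$ through $D$ depends only on $\der D$, and its absolute value is at most $\Fill(\der D)$.
\end{Lem}
{\sc Proof.}
The form $\iota_\eta\mathrm{vol}$ is closed, hence exact, and this gives the first claim. It has norm at most one and vanishes on multivectors of degree less than $Q-1$. So the flux through any chain $D'$ with $\der D'=\der D$ is at most $\A(D')$ in absolute value.
\qed

\begin{Rem}\label{sharp}{\rm
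Fix a chain $D$ through which $X_1$ has nonzero flux. For $\lambda\geq1$ the cycle $\der(\delta_\lambda D)$ has mass at most $C\lambda^{Q-2}$, and by Lemma~\ref{flux} all its fillings have mass at least $\lambda^{Q-1}/C$. Hence the exponent in \eqref{coarse} cannot be lowered in any group.}
\end{Rem}

We also need coordinates adapted to a connected subgroup $P$, with Lie algebra $\p$ and codimension $r$, see Section~1.2 of \cite{CG}. A weak Malcev basis through $\p$ gives a map $\gamma(y)=\exp(y_1Y_1)\cdots\exp(y_rY_r)$ such that
\begin{equation}\label{coord}
P\times\R^r\ni(p,y)\longmapsto p\,\gamma(y)\in\G
\end{equation}
is a polynomial diffeomorphism with polynomial inverse. It carries $dp\,dy$ to a Haar measure. In these coordinates, a left invariant field of $\G$ is a combination of left invariant fields of $P$ and of the $\der_{y_j}$, with coefficients that are polynomials in $y$.

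We write $\p^1=\p$ and $\p^{i+1}=[\p,\p^i]$, and similarly for $\g$. By \cite{Gui}, a ball of radius $L\geq1$ for a left invariant Riemannian metric on $P$ has volume comparable to $L^{q(P)}$, where $q(P)=\sum_{i\geq1}\dim\p^i$. Since $q(\G)=Q$, we have
\begin{equation}\label{growth}
Q-q(P)=\sum_{i\geq1}\dim(\g^i/\p^i).
\end{equation}
For large $L$ we fix a smooth function $\theta_L:P\to[0,1]$ that equals one on the ball of radius $L$ and vanishes outside the ball of radius $4L$, and whose left invariant derivatives of any positive order are $O(1/L)$. It is obtained by convolving a $(1/L)$-Lipschitz cutoff with a fixed mollifier.

\section{The div-curl system in stratified groups}\label{sectsystem}

We write $\cD=(\dv,\curl)$ for the system \eqref{divcurl}. For left invariant fields $X,Y$ and a 1-form $\alpha$ we have
\begin{equation}\label{cartan}
d\alpha(X\wedge Y)=X\alpha(Y)-Y\alpha(X)-\alpha([X,Y]).
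\end{equation}
It follows that
\begin{equation}\label{curld}
\curl\alpha_H=d\alpha|_K.
\end{equation}
Let $\varpi$ be a unitary representation of $\G$ and let $\cE_\varpi$ be its space of smooth vectors. The Lie algebra acts on $\cE_\varpi$, so $\cD v$ is defined for $v\in\cE_\varpi^m$. We say that $\cD$ satisfies the {\em Rockland condition} if it is injective on $\cE_\varpi^m$ for every nontrivial irreducible $\varpi$.

\begin{Lem}\label{kernel}
Under the Rockland condition there is a matrix kernel $k$, smooth outside the identity and homogeneous of degree $1-Q$, such that
\begin{equation}\label{repr}
\xi(x)=\int_\G k(y^{-1}x)\,\cD\xi(y)\,dy
\end{equation}
for every smooth horizontal field $\xi$ that tends to zero at infinity and for which $\cD\xi$ has compact support.
\end{Lem}
{\sc Proof.}
The square matrix operator $\cD^t\cD$ is left invariant, formally selfadjoint and homogeneous of degree $2<Q$. It satisfies the Rockland condition, because $\lan\cD^t\cD v,v\ran=\|\cD v\|^2$. By the theorem of Helffer and Nourrigat \cite{HN} it is hypoelliptic, see \cite{DH} for the case of systems. A hypoelliptic operator with these properties has a fundamental solution that is smooth outside the identity, is homogeneous of degree $2-Q$ and inverts the operator on both sides on test functions. This is proved in \cite{Fol} for scalar operators and in \cite{BFT} for matrices. One integration by parts gives \eqref{repr} when $\xi$ has compact support.

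In general, fix a test function $h$ equal to one on $\{\|y\|\leq1\}$, set $h_R=h\circ\delta_{1/R}$ and apply the formula to $h_R\xi$. The term with the derivatives of $h_R$ is supported where $R\leq\|y\|\leq CR$, and it is bounded by $C|\xi|/R$. Its contribution at a fixed point is at most $C\sup_{\|y\|\geq R}|\xi(y)|$, which tends to zero.
\qed

\vskip.2cm
The next equivalence is an instance of a known principle, see \cite{Rot}.

\begin{Pro}\label{liouville}
The Liouville property is equivalent to the Rockland condition.
\end{Pro}
{\sc Proof.}
Assume the Liouville property. Let $\varpi$ be nontrivial and irreducible and let $v\in\cE_\varpi^m$ satisfy $\cD v=0$. For every vector $u$, the functions $\xi_i(x)=\lan\varpi(x)v_i,u\ran$ form a bounded solution, so they are constant. Thus the $v_i$ are invariant vectors, and they vanish.

Conversely, let $\xi$ be a bounded solution. We apply \eqref{repr} to $h_R\xi$ and differentiate along $X_i$, with $i\leq m$, at a fixed point $x$. Since $X_ik$ is homogeneous of degree $-Q$, we get $|X_i\xi_j(x)|\leq C/R$ for all large $R$. Hence each $\xi_j$ is constant.
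\qed

\vskip.2cm
We say that $\G$ has a {\em Heisenberg quotient} if $K^\perp$ contains a nonzero decomposable form. If $a\wedge b=f([\cdot,\cdot])$ is such a form, then the functionals $a,b,f$ define a graded surjective homomorphism onto $\He^1$. Conversely, every such homomorphism gives such a form. The groups that satisfy the conclusion of the next lemma are called hypergenerated in \cite{LNPV}, where they are studied in detail.

\begin{Lem}\label{hyper}
If $\G$ has no Heisenberg quotient, then $[\h,\h]=\g^2$ for every subalgebra $\h$ of codimension one.
\end{Lem}
{\sc Proof.}
In a nilpotent Lie algebra, a subalgebra of codimension one contains the derived algebra. So $\h=U\oplus\g^2$ for a hyperplane $U$ of $V_1$. A nonzero functional on $V_2$ that vanishes on $[U,U]$ would give a nonzero form in $K^\perp$ that vanishes on $\Lambda^2U$, and such a form is decomposable. Hence $[U,U]=V_2$. The ideal $[\h,\h]$ then contains $V_2$, so it equals $\g^2$.
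\qed

\section{Fillings under the Liouville property}\label{sectfill}

The aim of this section is the positive half of Theorem~\ref{main}.

\begin{The}\label{thmfill}
If $\G$ has the Liouville property, then every cycle $T$ of codimension two bounds a chain $D$ that satisfies \eqref{coarse}.
\end{The}

We regard a current of codimension $c$ as a $c$-form with distributional coefficients. The boundary then becomes $d$, up to sign. For a chain, the coefficients are measures and the total variation is the mass. In this section $C$ depends only on the group and its metric.

\begin{Lem}\label{hodge}
Let $\G$ have the Liouville property, let $D_0$ be a chain of codimension one and let $M=\M(\der D_0)$. Then $D_0=d\phi+\beta$, where the function $\phi$ and the 1-form $\beta$ are locally integrable, $\phi(x)=O(\|x\|^{2-Q})$ outside a compact set, and
\begin{equation}\label{weak}
\int_E|\beta|\leq CM\big(1+|E|^{1/Q}\big)
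\end{equation}
for every Borel set $E$.
\end{Lem}
{\sc Proof.}
For $Y\in\g$ let $R_Y(x)=x\exp Y$. This map is the flow of $Y$ at time one. It preserves the volume and acts on left invariant forms by a constant matrix. Fix a smooth probability density $\varrho$ on $\g$ with compact support and set
\[
\cR\omega=\int_\g\varrho(Y)\,R_Y^*\omega\,dY,\qquad
\cI\omega=-\int_0^1\!\!\int_\g\varrho(Y)\,R_{tY}^*\iota_Y\omega\,dY\,dt.
\]
Then $d\cR=\cR d$, and Cartan's formula gives $\omega=\cR\omega+d\cI\omega+\cI d\omega$. The operator $\cR$ is a convolution with a smooth, compactly supported matrix kernel. For every $t>0$, the inner integral in $\cI$ is a convolution with a kernel whose $L^1$ norm is bounded independently of $t$. Hence $\cI$ maps compactly supported measures to compactly supported $L^1$ forms, with bounded norm.

Let $F=dD_0$, whose total variation is $M$. Let $\Gamma$ be the fundamental solution of $\sum_{i\leq m}X_i^2$ that is homogeneous of degree $2-Q$, see \cite{Fol}. We define
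\[
\psi(x)=\int_\G\Gamma(y^{-1}x)\,\dv(\cR D_0)_H(y)\,dy,\qquad \alpha=\cR D_0-d\psi.
\]
The function $\psi$ is smooth and $O(\|x\|^{2-Q})$ at infinity, and $\alpha_H$ tends to zero. Moreover $d\alpha=\cR F$ and $\dv\alpha_H=0$.

Call a function admissible if it has the form $x\mapsto\int G(y^{-1}x)\,F(dy)$, where $G$ is smooth, does not depend on $D_0$, and is $O((1+\|x\|)^{1-Q})$ together with each of its left invariant derivatives. Admissible functions form a vector space that is stable under left invariant derivatives and contains the coefficients of $\cR F$. By \eqref{curld} and \eqref{repr}, the coefficients of $\alpha_H$ are admissible, with $G$ given by convolutions of test functions with $k$. By \eqref{cartan},
\[
\alpha([X,Y])=X\alpha(Y)-Y\alpha(X)-\cR F(X\wedge Y),
\]
and induction on the layers shows that all coefficients of $\alpha$ are admissible. Comparison with a Carnot-Carath\'eodory ball of volume $|E|$ gives $\int_E\|y^{-1}x\|^{1-Q}dx\leq C|E|^{1/Q}$. Therefore $\int_E|\alpha|\leq CM|E|^{1/Q}$.

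The claim follows with $\phi=\psi+\cI D_0$ and $\beta=\alpha+\cI F$.
\qed

\vskip.2cm
Now we use that $D_0$ has integer multiplicities. Since $d\phi=D_0-\beta$, the function $\phi$ has locally bounded variation in the classical sense. The absolutely continuous part of $d\phi$ is $-\beta$ and there is no Cantor part. The jump part is $D_0$, so that
\begin{equation}\label{jump}
\phi^+-\phi^-\in\Z\qquad\mbox{$\mu_{n-1}$-a.e. on the jump set $J$ of $\phi$.}
\end{equation}
We refer to Chapter~3 of \cite{AFP} for these notions, for the chain rule and for the coarea formula.

\begin{Pro}\label{levelvol}
Let $\phi$ be as in Lemma~\ref{hodge} and let $E=\{\operatorname{dist}(\phi,\Z)>1/4\}$. Then
\[
|E|^{1/Q}\leq C\big(1+M^{\frac1{Q-2}}\big).
\]
\end{Pro}
{\sc Proof.}
Set $w=\sin^2(\pi\phi)$. By \eqref{jump} and the chain rule, $w$ belongs to $W^{1,1}_{loc}$ and $|dw|\leq\pi|\beta|$. Let $E_j=\{w>2^{-j}\}$, so that $E=E_1$. By the decay of $\phi$, these sets are bounded and
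\[
\Lambda=\sup_{j\geq1}\,2^{-\frac{j}{Q-2}}\,|E_j|^{1/Q}<\infty.
\]
We use the truncation method of Maz'ya. Inequality \eqref{sob} for the function $\min\{(w-2^{-j-1})_+,2^{-j-1}\}$, followed by \eqref{weak}, gives
\[
2^{-j}|E_j|^{\frac{Q-1}{Q}}\leq C\int_{E_{j+1}}|\beta|\leq CM\big(1+|E_{j+1}|^{1/Q}\big).
\]
We multiply by $2^{-j/(Q-2)}$ and take the supremum over $j$, obtaining $\Lambda^{Q-1}\leq CM(1+\Lambda)$. Thus either $\Lambda\leq1$ or $\Lambda^{Q-2}\leq2CM$.
\qed

\begin{Pro}\label{round}
With the same notation, there is a chain $D$ such that $\der D=\der D_0$ and $\M(D)\leq2\int_E|\beta|$.
\end{Pro}
{\sc Proof.}
For $t\in(1/4,3/4)$ let $g_t=\lfloor\phi+t\rfloor$. This integer valued function has compact support, since $\phi$ tends to zero at infinity. By the coarea formula it has bounded variation for a.e.\ $t$. For these $t$, the current $D_t=D_0-dg_t$ is a chain with the same boundary as $D_0$.

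For a.e.\ $t$ we have $\phi^\pm+t\notin\Z$ at $\mu_{n-1}$-a.e.\ point of $J$. At such points the traces of $g_t$ are $\lfloor\phi^\pm+t\rfloor$, and by \eqref{jump} the functions $g_t$ and $\phi$ have the same jump. So $D_t$ has no mass on $J$, and
\[
\M(D_t)=|dg_t|(\G\sm J)\leq\sum_{l\in\Z}\big|d1_{\{\phi\geq l-t\}}\big|(\G\sm J).
\]
The coarea formula for the truncation of $\phi$ between the levels $l-3/4$ and $l-1/4$ gives
\[
\int_{1/4}^{3/4}\big|d1_{\{\phi\geq l-t\}}\big|(\G\sm J)\,dt
=\int_{\{l-3/4<\phi<l-1/4\}}|\beta|.
\]
Summing over $l$, we find $\int_{1/4}^{3/4}\M(D_t)\,dt\leq\int_E|\beta|$, and some $D_t$ has the required mass.
\qed

\vskip.2cm
\noindent
{\sc Proof of Theorem~\ref{thmfill}.}
Since $\G$ is diffeomorphic to $\R^n$, the cycle $T$ bounds a chain $D_0$, for instance a cone. We apply Lemma~\ref{hodge}, where $M=\M(T)$. By \eqref{weak} and Proposition~\ref{levelvol}, the chain of Proposition~\ref{round} satisfies
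\[
\M(D)\leq CM\big(1+|E|^{1/Q}\big)\leq C\big(M+M^{\frac{Q-1}{Q-2}}\big).
\]
\qed

\section{Submanifolds with large fillings}\label{sectlarge}

We turn to the converse.

\begin{The}\label{thmlarge}
If $\G$ does not have the Liouville property, then there are smooth, closed, oriented, embedded submanifolds of codimension two that violate \eqref{isop} for any given $C$.
\end{The}

There are two constructions, according to whether $\G$ has a Heisenberg quotient or not. In both of them, the positive constants $c$ and $C$ do not depend on the large parameter $L$.

\begin{Pro}\label{heisquot}
If $\G$ has a Heisenberg quotient, then \eqref{isop} fails.
\end{Pro}
{\sc Proof.}
We represent $\He^1$ as $\R^3$ with horizontal fields $\der_1$ and $\der_2+y_1\der_3$. The closed curve
\[
\ell(t)=(-3\sin t\cos t,\ \cos t,\ \sin^3t)
\]
is smooth, embedded and tangent to the kernel of $\vartheta=dy_3-y_1dy_2$. It bounds a compact, oriented, embedded surface $S$, and
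\begin{equation}\label{front}
\int_Sdy_2\wedge dy_3=\int_\ell y_2\,dy_3=\frac{3\pi}4.
\end{equation}
Let $\Pi:\G\to\He^1$ be a graded surjective homomorphism, let $P$ be its kernel and let $q=q(P)$. If $P$ is trivial, then $\A(\ell)=0$, while $\Fill(\ell)>0$ by \eqref{front} and Lemma~\ref{flux}. So we may assume that $P$ is not trivial.

A smooth section of $\Pi$ identifies $\G$ with $P\times\He^1$, as in \eqref{coord}. By left invariance, the metric induced on $P\times S$ is equivalent to a product metric. By the coarea formula and Sard's theorem, some superlevel set $\Omega$ of $\theta_L$ is a compact smooth domain of $P$ with volume at least $cL^q$ and boundary area at most $CL^{q-1}$. We consider $D=\Omega\times S$.

The form $\Pi^*\vartheta$ is conormal to $\Omega\times\ell$ and has no horizontal part. Hence $\A(\Omega\times\ell)=0$, and
\[
\A(\der D)\leq\M(\der\Omega\times S)\leq CL^{q-1}.
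\]
Choose $X\in V_1$ that is mapped to $\der_1$. The restriction of $\iota_X\mathrm{vol}$ to $P\times S$ is a nonzero constant multiple of $dp\wedge dy_2\wedge dy_3$. By \eqref{front}, the flux of $X$ through $D$ is at least $cL^q$ in absolute value.

We round the corner $\der\Omega\times\ell$ of $D$ inside $P\times S$. This changes both quantities as little as we wish and makes the boundary a smooth embedded submanifold. By Lemmas~\ref{area} and \ref{flux}, inequality \eqref{isop} would then imply $q(Q-2)\leq(q-1)(Q-1)$, that is $q\geq Q-1$. But $q\leq Q-3$ by \eqref{growth}.
\qed

\vskip.2cm
For the other groups we need two lemmas. The first one concentrates a solution of the system near a subgroup of slow growth.

\begin{Lem}\label{localize}
Assume that $\G$ has neither the Liouville property nor a Heisenberg quotient. Then there are a connected subgroup $P$ with $q(P)\leq Q-5$, a unitary character $\chi$ of $P$ and a nonzero Schwartz function $v:\R^r\to\C^m$, such that
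\begin{equation}\label{zeta}
\zeta(p\,\gamma(y))=\chi(p)\,v(y)
\end{equation}
solves $\cD\zeta=0$.
\end{Lem}
{\sc Proof.}
By Proposition~\ref{liouville}, there are a nontrivial irreducible $\varpi$ and a nonzero $u\in\cE_\varpi^m$ with $\cD u=0$. Let $f\in\g^*\sm\{0\}$ be a functional associated with $\varpi$ by Kirillov's theory, \cite{CG}. We distinguish three cases.

Suppose that $f(\g^2)=0$. Then $\varpi$ is a character and $X$ acts as $if(X)$. The equation says that $u\in V_1^*\otimes\C$ is orthogonal to $f|_{V_1}\neq0$ and that $f\wedge u$ vanishes on $K$. The real or the imaginary part of $u$ gives a nonzero decomposable form in $K^\perp$. So this case does not occur.

Suppose that $f(\g^2)\neq0$ and $f(\g^3)=0$. Let $\p\supset\g^2$ be the radical of the form $f([\cdot,\cdot])$. The restriction of this form to $V_1$ belongs to $K^\perp$, so it is not decomposable and $\p$ has codimension $r\geq4$. Also $\p^2\neq\g^2$, because $f(\p^2)=0$. Hence $Q-q(P)\geq5$ by \eqref{growth}. The quotient of $\g$ by the ideal $\p\cap\ker f$ is a Heisenberg algebra of dimension $r+1$, and $\varpi$ is a Schr\"odinger representation of this quotient. The subgroup $P$ acts by a character $\chi$, and matrix coefficients of smooth vectors are Schwartz functions modulo the centre. If $u_j\neq0$, then $\zeta_i(x)=\lan\varpi(x)u_i,u_j\ran$ is a nonzero solution of the form \eqref{zeta}.

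Suppose finally that $f(\g^3)\neq0$. Let $\p$ be a polarizing subalgebra for $f$ and let $\chi(\exp Y)=e^{if(Y)}$ on $P$. Then $\varpi$ acts by right translations on the functions that satisfy $\zeta(px)=\chi(p)\zeta(x)$ and are square integrable on $P\backslash\G$. Its smooth vectors are those for which $\zeta\circ\gamma$ is a Schwartz function, see Section~4.1 of \cite{CG}. Thus $u$ itself is a solution of the form \eqref{zeta}, and it remains to estimate $q(P)$.

Since $f(\p^2)=0$, the terms $i=2$ and $i=3$ in \eqref{growth} are both positive. This suffices if $r\geq3$. Assume that $r\leq2$. The subalgebra $\p$ is proper, so it is contained in a subalgebra $\h$ of codimension one. By Lemma~\ref{hyper} we have $[\h,\h]=\g^2\neq\p^2$. Thus $r=2$ and $\p$ has codimension one in $\h$, so it contains $[\h,\h]=\g^2$. It follows that $\p$ and $\p^2$ are ideals of $\g$. If $\g^2/\p^2$ had dimension one, then $\g$ would act trivially on it, and $\g^3\subset\p^2\subset\ker f$, a contradiction. Therefore the first three terms of \eqref{growth} add up to at least $2+2+1$.
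\qed

\vskip.2cm
The second lemma holds in every stratified group. It replaces a real cycle of bounded density with a submanifold, by the familiar device of taking the zeros of a random section of a line bundle with connection.

\begin{Lem}\label{random}
Let $\beta$ be a smooth real 1-form with compact support and $|d\beta|\leq1$. Let $N$ be the volume of the 1-neighbourhood of $\spt\beta$. Then there is a smooth, closed, oriented, embedded submanifold $\Sigma$ of codimension two, possibly empty, such that
\[
\M(\Sigma)\leq CN\qquad\mbox{and}\qquad
2\pi\Fill(\Sigma)\geq\Big|\int_\G\beta(\eta)\Big|-CN
\]
for every smooth horizontal field $\eta$ with $\dv\eta=0$ and $|\eta|\leq1$. Here $C$ depends only on the group and its metric.
\end{Lem}
{\sc Proof.}
Let $\{x_j\}_{j\geq1}$ be a maximal 1-separated subset of $\spt\beta$. It has at most $CN$ points. The balls $B_j=B(x_j,2)$ have overlap at most $C_0=C_0(\G)$, and their union $U$ has volume at most $CN$. Let $\psi_j:\G\to[0,1]$ be left translates of one test function, supported in $B_j$ and equal to one on $B(x_j,1)$. The function $\psi_0=\prod_{j\geq1}(1-\psi_j)$ vanishes on $\spt\beta$, equals one outside $U$ and satisfies $|d\psi_0|\leq C$. The Poincar\'e lemma, in exponential coordinates centred at $x_j$, gives smooth real functions $\phi_j$ with $|\beta-d\phi_j|\leq C$ on $B_j$.

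Let the numbers $z_j$ be independent and uniformly distributed in the unit disc of $\C$, and set
\[
\sigma=\psi_0+\sum_{j\geq1}z_j\,\psi_j\,e^{i\phi_j}.
\]
Each summand $\sigma'$ satisfies $|d\sigma'-i\beta\sigma'|\leq C$. By bounded overlap,
\begin{equation}\label{covariant}
|d\sigma-i\beta\sigma|\leq C\quad\mbox{on $U$},\qquad\sigma=1\quad\mbox{outside $U$}.
\end{equation}
Let $U_j=\{\psi_j>1/(4C_0)\}$ for $j\geq1$. Outside these sets we have $\sum_{j\geq1}\psi_j\leq1/4$ and $\psi_0\geq3/4$, hence $|\sigma|\geq1/2$. On $U_j$ we can write
\[
\sigma=\psi_j\,e^{i\phi_j}\,(z_j-h_j),
\]
where $h_j:U_j\to\C$ does not depend on $z_j$. The bounds on the summands and on $\beta-d\phi_j$ give $|dh_j|\leq C$.

We now average over $z_j$, keeping the other variables fixed. By Sard's theorem, zero is almost surely a regular value of $\sigma$ on $U_j$. By the coarea formula for $h_j$, the mean of $\mu_{n-2}(U_j\cap\{\sigma=0\})$ is at most $C$. Since $1/|z|$ is locally integrable in the plane, the mean of $|\sigma(x)|^{-1}$ is at most $C$ for each $x\in U_j$. Summing over $j$, we find values of the $z_j$ for which zero is a regular value and $\Sigma=\sigma^{-1}(0)$ satisfies
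\[
\M(\Sigma)+\int_U|\sigma|^{-1}\leq CN.
\]
By \eqref{covariant}, the form $d\arg\sigma=\operatorname{Im}(d\sigma/\sigma)$ satisfies $\int_\G|d\arg\sigma-\beta|\leq CN$.

For a.e.\ $t\in(0,2\pi)$, the preimage under $\sigma$ of the ray $[0,\infty)e^{it}$ is a compact, smooth, oriented hypersurface with boundary $\Sigma$. By the coarea formula, $\int_\G(d\arg\sigma)(\eta)$ is the integral over $t$ of the flux of $\eta$ through these hypersurfaces. By Lemma~\ref{flux}, its absolute value is at most $2\pi\Fill(\Sigma)$.
\qed

\begin{Pro}\label{dense}
If $\G$ has neither the Liouville property nor a Heisenberg quotient, then \eqref{isop} fails.
\end{Pro}
{\sc Proof.}
We take $P$ and $\zeta$ from Lemma~\ref{localize}, normalized so that $|\zeta|\leq1$, and write $q=q(P)$. Fix a test function $h:\R^r\to[0,1]$ equal to one near the origin and a small $\varepsilon>0$, to be chosen later. We use the cutoff
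\[
g_L(p\,\gamma(y))=\theta_L(p)\,h(L^{-\varepsilon}y).
\]
For large $L$ we have $\int g_L|\zeta|^2\geq2cL^q$. So we can take as $\eta$ the real or the imaginary part of $\zeta$ in such a way that $\xi=g_L\eta$ satisfies
\begin{equation}\label{pairing}
\int_\G\lan\xi,\eta\ran\geq cL^q.
\end{equation}
In the coordinates \eqref{coord}, left invariant fields have coefficients that are polynomial in $y$, while $v$ is a Schwartz function. Hence $\xi$ and each of its left invariant derivatives are bounded uniformly in $L$. Since $\curl\eta=0$, every term of $\curl\xi$ contains a derivative of $g_L$. A derivative of $\theta_L$ is $O(1/L)$. A derivative of $h(L^{-\varepsilon}y)$ is supported where $|y|\geq cL^\varepsilon$, and there the product of $v$ with any polynomial is smaller than any power of $1/L$. Therefore $|\curl\xi|\leq C/L$.

Next we extend $\xi$ to a 1-form $\alpha$ with $\alpha_H=\xi$. Choose a complement $K'$ of $K$ in $\Lambda^2V_1$. The bracket maps $K'$ isomorphically onto $V_2$. So we can define $\alpha$ on $V_2$ by
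\[
\alpha\Big(\sum_{i<j}\kappa_{ij}[X_i,X_j]\Big)=\sum_{i<j}\kappa_{ij}(X_i\xi_j-X_j\xi_i),\qquad\kappa\in K',
\]
and we set $\alpha=0$ on the higher layers. By \eqref{cartan} and \eqref{curld}, the form $d\alpha$ vanishes on $K'$ and equals $\curl\xi$ on $K$. Thus $d\alpha$ is $O(1/L)$ on bivectors of degree two and $O(1)$ on those of degree at least three. It follows that, for a small constant $c_1>0$, the form
\[
\beta=c_1L^3\,\delta_{1/L}^*\alpha
\]
satisfies $|d\beta|\leq1$. The field $\eta_L$ with coefficients $\eta_i\circ\delta_{1/L}$ has zero divergence and norm at most one. By \eqref{pairing},
\begin{equation}\label{bigflux}
\int_\G\beta(\eta_L)=c_1L^{Q+2}\int_\G\lan\xi,\eta\ran\geq cL^{Q+q+2}.
\end{equation}

We estimate the volume $N$ of the 1-neighbourhood of $\spt\beta$. This neighbourhood is contained in $\delta_L(\spt g_L\cdot B)$, where $B$ is the unit ball, because $\delta_{1/L}B\subset B$. For $x\in B$ write $\gamma(y)x=p'\gamma(y')$. The coordinates of $p'$ and $y'$ are polynomials in $(y,x)$, of degree at most some $b\geq1$ that does not depend on $\varepsilon$. On $\spt g_L$ they are $O(L^{b\varepsilon})$. We choose $\varepsilon=1/(brQ)$. Then $\spt g_L\cdot B$ is contained in the product of a ball of $P$ of radius $CL$ and a ball of $\R^r$ of radius $CL^{1/(rQ)}$. Hence
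\[
N\leq CL^{Q+q+1/Q}.
\]
For large $L$, Lemma~\ref{random}, Lemma~\ref{area} and \eqref{bigflux} give submanifolds $\Sigma_L$ with
\[
\cS^{Q-2}(\Sigma_L)\leq C\,\M(\Sigma_L)\leq CL^{Q+q+1/Q},\qquad
\Fill(\Sigma_L)\geq cL^{Q+q+2}.
\]
If \eqref{isop} were true, we would have $(Q+q+2)(Q-2)\leq(Q+q+1/Q)(Q-1)$. This means $Q-q-4\leq(Q-1)/Q<1$, and it contradicts $q\leq Q-5$.
\qed

\vskip.2cm
\noindent
{\sc Proof of Theorems~\ref{thmlarge} and \ref{main}.}
Propositions~\ref{heisquot} and \ref{dense} together prove Theorem~\ref{thmlarge}, which says that (i) implies (iv). By Theorem~\ref{thmfill}, (iv) implies (iii). Assume (iii), fill $\delta_\lambda T$ and dilate the filling back. By \eqref{scaling},
\[
\Fill(T)\leq C\lambda^{1-Q}\Big(\M(\delta_\lambda T)+\M(\delta_\lambda T)^{\frac{Q-1}{Q-2}}\Big)
\longrightarrow C\,\A(T)^{\frac{Q-1}{Q-2}}
\]
as $\lambda\to\infty$. This is (ii). Finally, (ii) implies (i) by Lemma~\ref{area}.
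\qed

\vskip.2cm
\noindent
{\sc Proof of Corollary~\ref{sobolev}.}
For a.e.\ $t>0$ the set $\Omega_t=\{|u|\geq t\}$ is a compact smooth domain of $S$. By Minkowski's integral inequality, the assumption on $S$ and (ii), the left hand side is at most
\[
\int_0^\infty\A(\Omega_t)^{\frac{Q-2}{Q-1}}\,dt\leq C\int_0^\infty\A(\der\Omega_t)\,dt.
\]
The density of $\A$ on $\der\Omega_t$ is $|\nabla_Hu\wedge\nu_H|/|\nabla^Su|$, where $\nabla^S$ is the Riemannian gradient on $S$. The numerator does not depend on the extension of $u$. The Riemannian coarea formula concludes the proof.
\qed

\section{Groups with the Liouville property}\label{sectalgebra}

It remains to prove Theorem~\ref{algebra}. Its positive statements are contained in the next result.

\begin{The}\label{thmalg}
If $K^\perp\otimes\C$ contains no nonzero decomposable form, or if $\G$ is a complex stratified group, then $\cD$ satisfies the Rockland condition.
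\end{The}

Let $\hat\g$ be the free complex Lie algebra on $V_1\otimes\C$, divided by the ideal generated by $K$. It is graded and may have infinite dimension. Let $\fk$ be the kernel of the natural surjection $\hat\g\to\g_\C=\g\otimes\C$. Then
\[
\fm=\fk/[\fk,\fk]
\]
is a positively graded $\g$-module. We use the following fact twice. If $\varpi$ is nontrivial and irreducible, then $\cE_\varpi$ has no nonzero finite dimensional submodule on which $\g$ acts nilpotently. Indeed, by Engel's theorem such a submodule would contain a nonzero invariant vector.

\begin{Lem}\label{cocycle}
Let $\varpi$ be nontrivial and irreducible. If every homomorphism of $\g$-modules $\fm\to\cE_\varpi$ vanishes, then $\cD$ is injective on $\cE_\varpi^m$.
\end{Lem}
{\sc Proof.}
Let $\cD v=0$. Consider the Lie algebra $\g_\C\ltimes\cE_\varpi$, with bracket
\[
[(X,u),(Y,w)]=([X,Y],Xw-Yu).
\]
The equation $\curl v=0$ says that the elements $(X_i,v_i)$ satisfy the relations in $K$. So $X_i\mapsto(X_i,v_i)$ extends to a homomorphism on $\hat\g$. It maps $\fk$ into the abelian ideal $\cE_\varpi$ and induces a homomorphism of modules $\fm\to\cE_\varpi$, which vanishes by assumption. Thus it descends to $\g_\C$, and we obtain a linear map $v:\g\to\cE_\varpi$ such that $v(X_i)=v_i$ for $i\leq m$ and
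\begin{equation}\label{coc}
v([X,Y])=Xv(Y)-Yv(X).
\end{equation}
Let $\mathfrak n\neq\g$ be the ideal of the elements that act as zero. By \eqref{coc}, the restriction of $v$ to $\mathfrak n$ is a homomorphism of modules. Its image has finite dimension and $\g$ acts on it nilpotently, so $v(\mathfrak n)=0$.

Take $Z\in\g$ whose class in $\g/\mathfrak n$ is central and nonzero. By Schur's lemma, $Z$ acts as a scalar $\lambda\neq0$. Then \eqref{coc} gives $0=v([Z,X])=\lambda v(X)-Xv(Z)$. Hence $v_i=X_iu$, with $u=v(Z)/\lambda$. Finally, $\sum_i\|v_i\|^2=-\lan\dv v,u\ran=0$.
\qed

\begin{Pro}\label{finite}
If $K^\perp\otimes\C$ contains no nonzero decomposable form, then $\fm$ has finite dimension.
\end{Pro}
{\sc Proof.}
Let $\hat\g'=[\hat\g,\hat\g]$. The quotient $\hat\g'/[\hat\g',\hat\g']$ is a module over the symmetric algebra of $V_1\otimes\C$. It is generated by $\Lambda^2V_1$, and the generators satisfy the Jacobi relations and those in $K$. So it is a quotient of the module with this presentation, which is the Koszul module of \cite{PS}. By Lemma~2.4 of that paper, the Koszul module has finite dimension exactly when $K^\perp\otimes\C$ contains no nonzero decomposable form. Since $\hat\g'$ is positively graded, it follows that $\hat\g'$ is a finitely generated Lie algebra.

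We have $\fk\subset\hat\g'$, and $\hat\g'/[\hat\g',\fk]$ is a central extension of $\g^2\otimes\C$. It is nilpotent and finitely generated, so it has finite dimension. The same then holds for $\fm/\g^2\fm=\fk/[\hat\g',\fk]$.

For $m<j\leq n+1$, let $\mathfrak a_j$ be the ideal spanned by $X_j,\ldots,X_n$, with $\mathfrak a_{n+1}=0$, and let $\fm_j=\fm/\mathfrak a_j\fm$. We have shown that $\fm_{m+1}$ has finite dimension, and we argue by induction up to $\fm_{n+1}=\fm$. Suppose that $\fm_j$ has finite dimension. On $\fm_{j+1}$ the element $Z=X_j$ commutes with $\g$ and raises the degree, and its cokernel is $\fm_j$. Hence $\fm_{j+1}$ is finitely generated over $\C[Z]$. The quotient $\fm_{j+1}/(Z-1)\fm_{j+1}$ is then a finite dimensional $\g$-module on which $Z$ is the identity. Since $Z\in[\g,\g]$ has trace zero, this quotient vanishes. So $\fm_{j+1}$ has rank zero over $\C[Z]$, that is, it has finite dimension.
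\qed

\begin{Pro}\label{complex}
If $\G$ is a complex stratified group and $\varpi$ is nontrivial and irreducible, then every homomorphism of $\g$-modules $\fm\to\cE_\varpi$ vanishes.
\end{Pro}
{\sc Proof.}
The complex structure splits $\g_\C$ into two conjugate commuting ideals $\g^+$ and $\g^-$, with first layers $V_1^+$ and $V_1^-$. Since $V_1^+\wedge V_1^-\subset K\otimes\C$, the subalgebras $\hat\g^\pm$ of $\hat\g$ generated by $V_1^\pm$ commute, and their sum is $\hat\g$. It follows that $\fk=(\fk\cap\hat\g^+)+(\fk\cap\hat\g^-)$. So $\fm$ is spanned by elements that are annihilated either by $\g^-$ or by $\g^+$.

Let $u\in\cE_\varpi$ be annihilated by $\g^-$. For $Z\in\g^+$ we have
\[
\|Zu\|^2=-\lan\bar ZZu,u\ran=-\lan Z\bar Zu,u\ran=0.
\]
Thus $u$ is invariant and $u=0$. The other case is symmetric.
\qed

\vskip.2cm
\noindent
{\sc Proof of Theorem~\ref{thmalg}.}
In the first case $\fm$ has finite dimension by Proposition~\ref{finite}. Since it is graded, $\g$ acts on it nilpotently, and its image in $\cE_\varpi$ under any homomorphism is zero. In the second case the same conclusion is given by Proposition~\ref{complex}. We conclude by Lemma~\ref{cocycle}.
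\qed

\vskip.2cm
\noindent
{\sc Proof of Theorem~\ref{algebra}.}
Statements (a) and (c) follow from Theorem~\ref{thmalg}, Proposition~\ref{liouville} and Theorem~\ref{main}. Statement (b) is Proposition~\ref{heisquot}.

In the quaternionic Heisenberg group of dimension seven we have $V_1=\C^2$, and $K^\perp$ is spanned by the K\"ahler form and by the real and imaginary parts of $dz_1\wedge dz_2$. The K\"ahler form defines a quotient isomorphic to the second Heisenberg group, with coordinates $(z,t)$ and complex horizontal fields $Z_j=\der_{z_j}+i\bar z_j\der_t$. The function $h=e^{it-|z|^2}$ is bounded and satisfies $\bar Z_1h=\bar Z_2h=0$. We pull it back to $\G$ and set $\xi=(h\,dz_1)_H$. Then
\[
\dv\xi=2\bar Z_1h=0,\qquad\curl\xi=(Z_2h)\,dz_2\wedge dz_1|_K=0.
\]
The real part of $\xi$ is a bounded nonconstant solution, and (d) follows from Theorem~\ref{main}.
\qed

\vskip.2cm
\noindent
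{\sc Proof of Corollary~\ref{htype}.}
In a group of Heisenberg type, $K^\perp$ consists of the forms $\lan J_z\cdot,\cdot\ran$, where $z\in V_2$ and $J_z^2=-|z|^2I$. For a nonzero complex $z$, polarization gives $J_zJ_{\bar z}+J_{\bar z}J_z=-2|z|^2I$. Hence the rank of $J_z$ is at least $m/2$, and Theorem~\ref{algebra}(a) applies if $m>4$. It also applies if $m=4$ and $\dim V_2=1$. If $m=4$ and $\dim V_2=2$, the group is the complex Heisenberg group and (c) applies. The only groups left are $\He^1$, where $m=2$, and the quaternionic group, where $m=4$ and $\dim V_2=3$. They fall under (b) and (d).
\qed

\end{document}
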